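\documentclass[12pt,fleqn]{amsart}

\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}

\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\numberwithin{equation}{section}

\newcommand{\con}{\mathfrak c}
\newcommand{\eps}{\varepsilon}
\newcommand{\SSS}{\mathcal S}
\newcommand{\er}{\mathbb R}
\newcommand{\en}{\mathbb N}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\ol}{\overline}
\newcommand{\sm}{\setminus}
\newcommand{\sub}{\subseteq}

\begin{document}

\title[Injective spaces $C(K)$]{The ccc compact spaces $K$ for which $C(K)$ is injective}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{46E15, 46M10, 54G05, 28C15}

\begin{abstract}
We prove that a ccc compact space $K$ is zero-dimensional whenever the Banach space $C(K)$ is injective; this applies to every $K$ with $C(K)$ isomorphic to $\ell_\infty$ or to $L_\infty[0,1]$.
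We also describe all such spaces $K$: they are built from extremally disconnected compacta by finitely many adjunctions.
\end{abstract}

\maketitle

\section{Introduction}

Given a compact Hausdorff space $K$, we write $C(K)$ for the Banach space of continuous real functions on $K$ and $M(K)=C(K)^*$ for the space of signed Radon measures.
We call $K$ {\em Stonean} if it is extremally disconnected, and {\em ccc} if every disjoint family of its open subsets is countable.
A Banach space $X$ is {\em $\lambda$-injective} if every operator $T$ from a subspace of a Banach space $Y$ into $X$ extends to an operator $Y\to X$ of norm at most $\lambda\|T\|$. It is {\em injective} if this holds for some $\lambda$.
By the Goodner--Nachbin--Kelley theorem, $C(K)$ is $1$-injective exactly when $K$ is Stonean.

The space $C(K)$ is isometric to a dual space if and only if $K$ is Stonean and the supports of normal measures have dense union in $K$, see \cite{DDLS}.
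Plebanek \cite{Pl15} showed that the second condition by itself allows $K$ to be connected.
Suppose now that $C(K)$ is only {\em isomorphic} to a dual space. Then it is complemented in its $1$-injective bidual, so it is injective. The space $K$ need not be Stonean, as one sees by identifying two non-isolated points of $\beta\en$.
This leads to the following problem, cf.\ \cite{Wo78} and \cite[Chapter 6]{DDLS}.

\begin{problem}\label{problem}
For which compact spaces $K$ is $C(K)$ injective? Must such a space be totally disconnected?
\end{problem}

Amir \cite{Am62,Am64} proved that if $C(K)$ is injective then $K$ has a dense open extremally disconnected subset.
If $C(K)$ is $\lambda$-injective with $\lambda<2$ then $K$ is Stonean (Amir \cite{Am62}, Isbell and Semadeni \cite{IS63}).
Wolfe \cite{Wo78} described the ccc spaces $K$ for which $C(K)$ is $\lambda$-injective with $\lambda<3$.
To our knowledge, for larger $\lambda$ both questions have been open even when $C(K)$ is isomorphic to $\ell_\infty$.

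We answer both questions for ccc spaces and all $\lambda$. Let $K^{[1]}$ be the set of those points of $K$ that have no extremally disconnected open neighbourhood. Put $K^{[0]}=K$ and $K^{[j+1]}=(K^{[j]})^{[1]}$.

\begin{theorem}\label{main}
If $K$ is a ccc compact space and $C(K)$ is injective then $K$ is zero-dimensional.

More precisely, let $C(K)$ be $\lambda$-injective. If $K^{[1]}\neq\emptyset$ then $\lambda\ge 2$, the space $K^{[1]}$ is ccc and $C(K^{[1]})$ is $(\lambda-1)$-injective.
Consequently $K^{[n]}=\emptyset$ for $n=\lfloor\lambda\rfloor$, and $K$ is a union of $n$ locally compact extremally disconnected subspaces.
\end{theorem}

A closed subset $R$ of a compact space $E$ is {\em regularly embedded} if it is empty or there is a positive operator $\Lambda:C(R)\to C(E)$ with $\Lambda 1=1$ and $(\Lambda g)|R=g$ for all $g$. Every retract is regularly embedded.
If $f:R\to L$ is a continuous map into a compact space, the {\em adjunction space} $E\cup_f L$ is the compact space obtained from the disjoint union of $E$ and $L$ by identifying each $e\in R$ with $f(e)$.
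Let $\SSS_1$ be the class of Stonean spaces, including the empty one. Let $\SSS_{n+1}$ consist of the spaces homeomorphic to some $E\cup_f L$, where $E$ is Stonean, $L\in\SSS_n$, and the domain of $f$ is regularly embedded in $E$.
Note that $\SSS_n\sub\SSS_{n+1}$.

\begin{theorem}\label{char}
For a ccc compact space $K$, the space $C(K)$ is injective if and only if $K\in\SSS_n$ for some $n$. More precisely,
\begin{itemize}
\item[(a)] if $K\in\SSS_n$ then $C(K)$ is $(2n-1)$-injective;
\item[(b)] if $K$ is ccc and $C(K)$ is $\lambda$-injective then $K\in\SSS_n$ for $n=\lfloor\lambda\rfloor$.
\end{itemize}
\end{theorem}

The number $\lfloor\lambda\rfloor$ is optimal in both theorems, see Example \ref{sharp}.
For spaces that are not ccc we do not settle Problem \ref{problem}, but we obtain a local form of Theorem \ref{main} under a weaker assumption.
Recall that a compact space is an {\em $F$-space} if its disjoint cozero subsets have disjoint closures. Stonean spaces and $\beta\en\sm\en$ are $F$-spaces.

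\begin{theorem}\label{local}
Let $K$ be any compact space such that $C(K)$ is injective or, more generally, is isomorphic to a complemented subspace of $C(Z)$ for a compact $F$-space $Z$.
Then every ccc subspace of $K$ is contained in a closed ccc subspace $H$ with $C(H)$ injective.
In particular, all separable subspaces of $K$ and the supports of all measures on $K$ are zero-dimensional.
\end{theorem}

Thus no non-degenerate continuum that supports a measure, such as the one from \cite{Pl15}, embeds into a space $K$ with $C(K)$ isomorphic to a dual space.
For the classical spaces we get the following.

\begin{corollary}\label{cor}
Let $X$ be $\ell_\infty$ or, more generally, $L_\infty(\mu)$ for a $\sigma$-finite measure $\mu$.
\begin{itemize}
\item[(a)] If $C(K)$ is isomorphic to a complemented subspace of $X$ then $K$ is zero-dimensional.
\item[(b)] Every closed subalgebra of $X$ that is complemented as a Banach subspace is the closed linear span of its idempotents.
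\item[(c)] For an infinite separable compact space $K$, the space $C(K)$ is isomorphic to $\ell_\infty$ if and only if $K\in\SSS_n$ for some $n$.
\end{itemize}
\end{corollary}

Studying Problem \ref{problem} through the multiple points of the Gleason cover is an idea from the papers quoted above, and for $\lambda<3$ our results overlap with Wolfe's description.
The norm estimate of Lemma \ref{jump} is of the kind used in \cite{Am62,IS63} and developed by Ditor \cite{Di73}. The counting argument in Lemma \ref{ccc} is Rosenthal's \cite{Ro70}.
What we add is an induction step valid for every $\lambda$ (Lemmas \ref{step} and \ref{cells}), together with a criterion for regular embeddings (Lemma \ref{diag}).

\section{Preliminaries}

For an operator $T:C(X)\to C(Y)$ and $y\in Y$ we write $T_y=T^*\delta_y\in M(X)$. In this way operators correspond to weak$^*$ continuous maps $Y\to M(X)$, and $\|T\|=\sup_y\|T_y\|$.
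If $F\sub X$ is closed then $M(F)$ is identified with the weak$^*$ closed subspace of $M(X)$ consisting of the measures concentrated on $F$.
The image of a measure $m$ under a continuous map $q$ is denoted by $q[m]$.
We often use the fact that the norm of $M(X)$ is weak$^*$ lower semicontinuous.

\begin{lemma}\label{fspace}
A closed ccc subspace $F$ of a compact $F$-space $Z$ is Stonean.
\end{lemma}

\begin{proof}
This is well known. Let $U,V$ be disjoint open subsets of $F$. By ccc they contain dense cozero subsets $\{f\neq 0\}$ and $\{g\neq 0\}$, where $f,g\in C(F)$.
Extend $|f|-|g|$ to $h\in C(Z)$. The closures of $\{h>0\}$ and $\{h<0\}$ are disjoint, and they contain $\ol{U}$ and $\ol{V}$, respectively.
\end{proof}

\begin{lemma}\label{ccc}
Let $X$ and $Y$ be compact, let $Y$ be ccc, and let $y\mapsto m_y\in M(X)$ be weak$^*$ continuous on $Y$. Then the closure $F$ of $\bigcup_{y\in Y}\supp m_y$ is ccc.
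\end{lemma}

\begin{proof}
Let $\{U_i:i\in I\}$ be a disjoint family of non-empty open subsets of $F$. Each $U_i$ meets the support of some $m_y$. Hence there is $f_i\in C(F)$ of norm one, vanishing outside $U_i$, such that $y\mapsto m_y(f_i)$ is not identically zero.

Fix $k\ge 1$ and consider the open sets $W_i=\{y: |m_y(f_i)|>1/k\}$. It is enough to check that only countably many of them are non-empty.
No point belongs to more than $k\sup_y\|m_y\|$ of these sets.
Given a non-empty open $O\sub Y$, take a maximal finite $s\sub I$ such that $O\cap\bigcap_{i\in s}W_i\neq\emptyset$. This open subset of $O$ meets no $W_i$ with $i\notin s$.
So a maximal disjoint family of non-empty open sets, each meeting only finitely many $W_i$, has dense union. Such a family is countable, and every non-empty $W_i$ meets one of its members.
\end{proof}

\begin{lemma}\label{jump}
Let $X$ be compact, let $e\in X$, and let $(m_i)$ be a net in $M(X)$ that converges weak$^*$ to $m$ and satisfies $\|m_i\|\le t$.
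Suppose that $B_i$ are Borel sets such that $m_i(B_i)\to 1$ and every neighbourhood of $e$ eventually contains $B_i$. Then $\|\delta_e-m\|\le t-1$.
\end{lemma}

\begin{proof}
Let $n_i$ be the restriction of $m_i$ to $B_i$. For $g\in C(X)$ we have
\[ |n_i(g)-g(e)m_i(B_i)|\le t\sup_{B_i}|g-g(e)|\to 0,\]
so $n_i\to\delta_e$ and $m_i-n_i\to m-\delta_e$. It remains to note that
\[\|m_i-n_i\|=\|m_i\|-\|n_i\|\le t-|m_i(B_i)|.\qedhere\]
\end{proof}

A continuous surjection $q:E\to K$ of compact spaces is {\em irreducible} if it maps no proper closed subset of $E$ onto $K$. In that case, for every non-empty open $V\sub E$ the set
\[ V^\#=\{x\in K: q^{-1}(x)\sub V\}\]
is open and non-empty. In particular, $E$ is ccc whenever $K$ is.
If we choose $y_V\in V^\#$ for every open neighbourhood $V$ of a point $e$, then the net $(y_V)$ converges to $q(e)$.

An irreducible surjection $q:E\to K$ with $E$ Stonean is called a {\em Gleason cover} of $K$.
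By \cite{Gl58}, every compact space has a Gleason cover, and every Stonean space $R$ is {\em projective}: given a continuous surjection $q:E\to K$ of compact spaces, each continuous map $R\to K$ is of the form $q\circ\psi$ with $\psi:R\to E$ continuous.
We say that $x\in K$ is a {\em multiple point} of $q$ if $q^{-1}(x)$ has more than one element.

\begin{lemma}\label{multiple}
If $q:E\to K$ is a Gleason cover then $K^{[1]}$ is the closure of the set of multiple points of $q$, and $q$ maps $E\sm q^{-1}(K^{[1]})$ homeomorphically onto $K\sm K^{[1]}$.
\end{lemma}

\begin{proof}
If an open set $U\sub K$ contains no multiple points then $q:q^{-1}(U)\to U$ is a closed continuous bijection. So it is a homeomorphism, and $U$ is extremally disconnected.
Conversely, if $x$ is a multiple point then some clopen $V\sub E$ splits $q^{-1}(x)$. The point $x$ lies in the closures of both of the disjoint open sets $V^\#$ and $(E\sm V)^\#$, so $x\in K^{[1]}$.
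\end{proof}

Let $q:E\to K$ be a continuous surjection. An {\em averaging family} for $q$ is a weak$^*$ continuous map $K\ni x\mapsto\mu_x\in M(E)$ such that $q[\mu_x]=\delta_x$ for every $x$.
Equivalently, $\mu_x=u_x$ for an operator $u:C(E)\to C(K)$ with $u(f\circ q)=f$ for $f\in C(K)$.
Note that $\mu_x(q^{-1}(x))=1$, so $\|\mu_x\|\ge 1$.

If $C(K)$ is $\lambda$-injective then $q$ has an averaging family bounded in norm by $\lambda$.
Conversely, if $E$ is Stonean and $q$ has such a family then $C(K)$ is $\lambda$-injective. Indeed, if the identity of a Banach space factors as $ST$ through a $1$-injective space, then that Banach space is $\|S\|\|T\|$-injective.

\begin{lemma}\label{drop}
Let $(\mu_x)$ be an averaging family for a Gleason cover $q:E\to K$. Suppose that $\|\delta_e-\mu_{q(e)}\|\le s$ whenever $q(e)$ is a multiple point. Then $\|\mu_x\|\le s$ for every $x\in K^{[1]}$.
\end{lemma}

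\begin{proof}
By Lemma \ref{multiple} and lower semicontinuity of the norm, we may assume that $x$ is a multiple point.
Since $\mu_x(q^{-1}(x))=1$, there is $e\in q^{-1}(x)$ such that $a=\mu_x(\{e\})\le 1/2$. Then
\[\|\delta_e-\mu_x\|-\|\mu_x\|=|1-a|-|a|\ge 0.\qedhere\]
\end{proof}

\section{Proof of Theorem \ref{main}}

The next lemma shows that an averaging family restricts to $K^{[1]}$, that the restriction again lives on a Stonean space, and that its norm is smaller.

\begin{lemma}\label{step}
Let $q:E\to K$ be a Gleason cover of a ccc compact space, and let $(\mu_x)$ be an averaging family for $q$ with $\|\mu_x\|\le\lambda$ for all $x$. Write
\[ L=K^{[1]},\qquad F=q^{-1}(L),\qquad \sigma_e=\delta_e-\mu_{q(e)}\quad (e\in E).\]
Then
\begin{itemize}
\item[(a)] $\sigma_e\in M(F)$ for every $e\in E$;
\item[(b)] $F$ is ccc and Stonean, and $L$ is ccc;
\item[(c)] $\mu_x\in M(F)$ and $\|\mu_x\|\le\lambda-1$ for every $x\in L$.
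\end{itemize}
\end{lemma}

\begin{proof}
(a) We have $q[\sigma_e]=0$. If $B\sub E\sm F$ is Borel then, by Lemma \ref{multiple}, $q(B)$ is Borel and $B=q^{-1}(q(B))$. Hence $\sigma_e(B)=0$.

(b) Let $F_0$ be the closure of $\bigcup_{e\in E}\supp\sigma_e$; by (a), $F_0\sub F$.
If $e\neq e'$ and $q(e)=q(e')$ then $\delta_e-\delta_{e'}=\sigma_e-\sigma_{e'}$, so $e,e'\in F_0$.
Thus $F_0$ contains the fibres of all multiple points. The set $L\sm q(F_0)$ is relatively open in $L$ and contains no multiple points, so it is empty.
If there were $e\in F\sm F_0$, then $q(e)\in q(F_0)$ would be a multiple point, which would give $e\in F_0$. Hence $F=F_0$.

The space $E$ is ccc and $e\mapsto\sigma_e$ is weak$^*$ continuous. So $F$ is ccc by Lemma \ref{ccc}, and Stonean by Lemma \ref{fspace}. Its image $L$ is ccc as well.

(c) If $x\in L$ and $e\in q^{-1}(x)$ then $\mu_x=\delta_e-\sigma_e\in M(F)$.
Now take any $e\in E$ and choose $y_V\in V^\#$ for every open neighbourhood $V$ of $e$.
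Lemma \ref{jump}, applied to the measures $\mu_{y_V}$ and the sets $q^{-1}(y_V)\sub V$, gives $\|\sigma_e\|\le\lambda-1$.
The required bound follows from Lemma \ref{drop}.
\end{proof}

We can now prove Theorem \ref{main}. Let $K$ be ccc, let $C(K)$ be $\lambda$-injective, and suppose that $L=K^{[1]}\neq\emptyset$.
Take a Gleason cover $q:E\to K$ with an averaging family bounded by $\lambda$.
By Lemma \ref{step}, $L$ is ccc and $(\mu_x)_{x\in L}$ is an averaging family for $q|F:F\to L$, bounded by $\lambda-1$.
Hence $\lambda-1\ge 1$. As $F$ is Stonean, $C(L)$ is $(\lambda-1)$-injective.

By induction, if $K^{[j]}\neq\emptyset$ then $\lambda-j\ge 1$, the space $K^{[j]}$ is ccc and $C(K^{[j]})$ is $(\lambda-j)$-injective.
So $K^{[n]}=\emptyset$ for $n=\lfloor\lambda\rfloor$, and $K$ is the union of the sets $K^{[j]}\sm K^{[j+1]}$ for $j<n$.
By Lemma \ref{multiple}, each of them is homeomorphic to an open subset of a Stonean space.

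Finally, let $C\sub K$ be non-empty and connected. Take the largest $j$ with $C\sub K^{[j]}$, and take $x\in C\sm K^{[j+1]}$.
The point $x$ has a Stonean neighbourhood $W$ in $K^{[j]}$ that is clopen in $K^{[j]}$. Then $C\sub W$, so $C=\{x\}$.
Thus $K$ is totally disconnected and, being compact, zero-dimensional.

\section{Proof of Theorem \ref{char}}

We start with part (a), which is clear for $n=1$. Let $K=E\cup_f L$, where $E$ is Stonean, $C(L)$ is $\lambda$-injective, and the domain $R$ of $f$ is regularly embedded in $E$ by means of $\Lambda$ (put $\Lambda=0$ if $R=\emptyset$). Then
\[ C(K)=\{(h,k)\in C(E)\times C(L): h|R=k\circ f\},\]
with the maximum norm. Let $T=(T_1,T_2)$ be an operator of norm one from a subspace of a Banach space $Y$ into $C(K)$.
Extend $T_1$ and $T_2$ to operators $U_1:Y\to C(E)$ and $U_2:Y\to C(L)$ with $\|U_1\|\le 1$ and $\|U_2\|\le\lambda$. The formula
\[ y\mapsto \big(U_1y-\Lambda((U_1y)|R-(U_2y)\circ f),\; U_2y\big)\]
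defines an extension of $T$ with values in $C(K)$ and of norm at most $\lambda+2$. Part (a) follows by induction.

For part (b) we need a way of finding regularly embedded sets. We first record a gluing procedure.
Let $W$ be a closed ccc subset of a Stonean space $E$. Let $(V_i)$ be a disjoint, hence countable, family of non-empty clopen subsets of $W$, and let $S^i:C(V_i)\to C(E)$ be uniformly bounded positive operators.
Extend the sets $V_i$ to clopen subsets of $E$ and subtract from each extension the preceding ones. This gives disjoint clopen sets $A_i\sub E$ with $A_i\cap W=V_i$.
A bounded continuous function on an open subset of $E$ extends uniquely to the closure of that subset, and the closure is clopen. So there is a positive operator $S:C(W)\to C(E)$ such that
\[ Sg=S^i(g|V_i)\mbox{ on } A_i,\qquad Sg=0 \mbox{ outside } \ol{\textstyle\bigcup_i A_i}.\]
We say that $S$ is {\em glued} from the operators $S^i$.

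\begin{lemma}\label{diag}
Let $W$ be a non-empty closed ccc subset of a Stonean space $E$. Suppose that there are an operator $T:C(W)\to C(E)$ and $c>0$ such that $|T_e(\{e\})|\ge c$ for every $e\in W$.
Then $W$ is regularly embedded in $E$.
\end{lemma}

\begin{proof}
For a positive operator $S:C(W)\to C(E)$ and $e\in W$ put
\[ d_S(e)=S_e(\{e\}),\qquad o_S(e)=S_e(W\sm\{e\})=S1(e)-d_S(e).\]
If $V$ is a clopen neighbourhood of $e$ in $W$ then $d_S\le S\chi_V$ on $V$, and $S\chi_V(e)\to d_S(e)$ as $V$ shrinks to $e$.
Hence $d_S$ is upper semicontinuous and $o_S$ is lower semicontinuous on $W$. Call $S$ {\em admissible} if it is positive and $d_S\ge c$ on $W$.

The operator $T$ is order bounded and $C(E)$ is Dedekind complete. By the Riesz--Kantorovich theorem (see \cite[Chapter 1]{AB06}) there is a positive operator $S$ with $|Tg|\le S|g|$ for all $g$.
Then $|T_e|\le S_e$ for every $e$, so $S$ is admissible.
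\medskip

{\sc Claim.} Let $\eps,\eta>0$ and let $S$ be admissible with $o_S\le\eta$. Then there is an admissible $S'$ such that $o_{S'}\le\eps$ and $\|S-S'\|\le 2\eta$.
\medskip

We first check that every non-empty open $O\sub W$ contains a non-empty clopen set $V$ such that
\begin{equation}\label{small}
S_e(V\sm\{e\})\le\eps\quad\mbox{for every } e\in V.
\end{equation}
Let $a=\inf_O d_S$. Choose $e_0\in O$ with $d_S(e_0)<a+\eps$, and then a clopen neighbourhood $V_0\sub O$ of $e_0$ with $S_{e_0}(V_0)<a+\eps$.
By continuity of $S\chi_{V_0}$, there is a clopen neighbourhood $V\sub V_0$ of $e_0$ such that $S_e(V_0)<a+\eps$ for $e\in V$. Since $d_S\ge a$ on $V$, we get (\ref{small}).

Take a maximal disjoint family $(V_i)$ of non-empty clopen sets satisfying (\ref{small}); its union is dense in $W$.
Let $U$ be glued from the restrictions of $S$ to the spaces $C(V_i)\sub C(W)$. Then $0\le U\le S$.
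For $e\in V_i$ the measure $U_e$ is the restriction of $S_e$ to $V_i$, so
\[ d_U(e)\ge c,\qquad o_U(e)\le\eps,\qquad (S-U)1(e)\le\eta.\]
By semicontinuity these inequalities hold for all $e\in W$. Choose a clopen set $N\sub E$ containing $W$ on which $(S-U)1\le 2\eta$.
The operator $S'=\chi_N\cdot U+\chi_{E\sm N}\cdot S$ is as claimed.
\medskip

Applying the claim repeatedly with $\eps=2^{-k}$, we get a sequence of admissible operators that converges in norm to an admissible $S$ with $o_S=0$.
Thus $S_e=S1(e)\,\delta_e$ and $S1(e)\ge c$ for $e\in W$.
Take a clopen set $N\supseteq W$ on which $S1\ge c/2$, and fix $w\in W$. Define $\Lambda g=Sg/S1$ on $N$ and $\Lambda g=g(w)$ outside $N$.
Then $\Lambda$ witnesses that $W$ is regularly embedded.
\end{proof}

\begin{lemma}\label{largest}
Let $F$ be a closed ccc subset of a Stonean space $E$. Then there is a partition $F=R\cup J$ into relatively clopen sets such that $R$ is regularly embedded in $E$, while no non-empty clopen subset of $J$ is.
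\end{lemma}

\begin{proof}
Take a maximal disjoint family $(V_i)$ of non-empty clopen subsets of $F$ that are regularly embedded in $E$, say by means of operators $\Lambda^i$.
Since $F$ is Stonean, $R=\ol{\bigcup_i V_i}$ is clopen in $F$. By maximality, $J=F\sm R$ is as required.
If $R\neq\emptyset$, let $S:C(R)\to C(E)$ be glued from the operators $\Lambda^i$. Then $Sg=g$ on every $V_i$, hence on $R$, and Lemma \ref{diag} applies.
\end{proof}

The following lemma carries the induction. In its proof we detach from $K$ the part lying around $R$. The set $J$ stays, and its lack of regularly embedded pieces is what makes the norm drop.

\begin{lemma}\label{cells}
Let $n\ge 1$, let $q:E\to K$ be a Gleason cover of a ccc compact space, and let $(\mu_x)$ be an averaging family for $q$.
If there is $t<n$ such that $\|\mu_x\|\le t$ for every $x\in K^{[1]}$, then $K\in\SSS_n$.
\end{lemma}

\begin{proof}
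We argue by induction on $n$. If $K^{[1]}=\emptyset$ then $K$ is Stonean. This covers the case $n=1$, because $\|\mu_x\|\ge 1$.
So let $n\ge 2$ and $L=K^{[1]}\neq\emptyset$, and let $F$ and $\sigma_e$ be as in Lemma \ref{step}.
Write $F=R\cup J$ as in Lemma \ref{largest}, and choose a clopen set $A\sub E$ with $A\cap F=J$. Put
\[ K_0=q(A\cup F)=q(A)\cup L.\]
This is a ccc compact space, and $q$ maps $E\sm(A\cup F)$ bijectively onto $K\sm K_0$.
Therefore the natural continuous map from the adjunction space $(E\sm A)\cup_{q|R}K_0$ to $K$ is a bijection, and so a homeomorphism.
The space $E\sm A$ is Stonean and $R$ is regularly embedded in it. It remains to prove that $K_0\in\SSS_{n-1}$.

Let $E_0$ be a minimal closed subset of $A\cup F$ with $q(E_0)=K_0$, and let $q_0=q|E_0$.
Then $q_0$ is irreducible, so $E_0$ is ccc. By Lemma \ref{fspace}, $q_0:E_0\to K_0$ is a Gleason cover.
Every non-empty open $V\sub A$ contains the whole $q$-fibre of some point of $K_0$, and hence meets $E_0$. So $A\sub E_0$.

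The set $A\cup F$ is the disjoint union of the compact sets $A$ and $R$, and $R$ is Stonean, hence projective.
So there is a continuous map $\psi:A\cup F\to E_0$ which is the identity on $A$ and satisfies $q_0\circ\psi=q$.
If $x\in K_0$ then $x=q(e)$ for some $e\in A\cup F$, and $\mu_x=\delta_e-\sigma_e\in M(A\cup F)$ by Lemma \ref{step}(a). We may therefore define
\[ \nu_x=\psi[\mu_x]\quad (x\in K_0),\qquad \tau_e=\delta_e-\nu_{q(e)}\quad (e\in E_0).\]
Then $(\nu_x)$ is an averaging family for $q_0$, and $\|\nu_x\|\le t$ for $x\in L$.
\medskip

{\sc Claim.} $\|\tau_e\|\le t-1$ for every $e\in E_0\cap F$.
\medskip

Suppose first that $e\notin A$. The set $E_0\sm A$ is open in $E_0$ and contained in $F$.
For every neighbourhood $V\sub E_0\sm A$ of $e$ that is open in $E_0$, choose $y_V\in K_0$ with $q_0^{-1}(y_V)\sub V$.
Then $y_V\in L$, so $\|\nu_{y_V}\|\le t$. Now apply Lemma \ref{jump} to the measures $\nu_{y_V}$ and the sets $q_0^{-1}(y_V)$.

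Suppose now that $e\in A$, that is, $e\in J$. For $a\in A$ the measure $\tau_a=\psi[\sigma_a]$ is concentrated on $\psi(F)\sub E_0\cap F$.
Let $V$ be a clopen neighbourhood of $e$ in $J$, and let $c>0$. Since $V$ is clopen in $E_0\cap F$, we can define an operator $T:C(V)\to C(E)$ by
\[ T_a=\tau_a|V\ \mbox{ for } a\in A,\qquad T_a=0\ \mbox{ for } a\in E\sm A.\]
The set $V$ is ccc and is not regularly embedded in $E$. By Lemma \ref{diag} there is a point $a=a(V,c)\in V$ with $|\tau_a(\{a\})|<c$, that is,
\[ |\nu_{q(a)}(\{a\})-1|<c.\]
As $V$ shrinks to $e$ and $c\to 0$, the net $a(V,c)$ converges to $e$. Moreover $q(a)\in L$, so $\|\nu_{q(a)}\|\le t$.
Lemma \ref{jump}, applied to the measures $\nu_{q(a)}$ and the sets $\{a\}$, completes the proof of the claim.
\medskip

Every multiple point of $q_0$ is a multiple point of $q$, so its fibre lies in $F$.
By the claim and Lemma \ref{drop}, $\|\nu_x\|\le t-1<n-1$ for every $x\in K_0^{[1]}$. The inductive assumption gives $K_0\in\SSS_{n-1}$.
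\end{proof}

Now let $K$ be ccc and let $C(K)$ be $\lambda$-injective. By Lemma \ref{step}(c), the assumption of Lemma \ref{cells} holds with $t=\lambda-1$ and $n=\lfloor\lambda\rfloor$.
This proves Theorem \ref{char}(b).

\section{Proof of Theorem \ref{local}}

An injective space $C(K)$ is complemented in $C(E)$, where $E\to K$ is a Gleason cover. So in either case there are a compact $F$-space $Z$ and operators
\[ T:C(K)\to C(Z),\qquad S:C(Z)\to C(K)\]
such that $ST$ is the identity. Let $H_0$ be the closure of a given ccc subspace of $K$, and define inductively
\[ F_k=\ol{\bigcup_{x\in H_k}\supp S_x}\sub Z,\qquad H_{k+1}=H_k\cup\ol{\bigcup_{z\in F_k}\supp T_z}\sub K.\]
By Lemma \ref{ccc} all these sets are ccc. Hence so are $H=\ol{\bigcup_k H_k}$ and $F=\ol{\bigcup_k F_k}$. By Lemma \ref{fspace}, $F$ is Stonean.

By weak$^*$ continuity, $S_x\in M(F)$ for every $x\in H$, and $T_z\in M(H)$ for every $z\in F$.
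Hence $T$ and $S$ induce operators $C(H)\to C(F)$ and $C(F)\to C(H)$ whose composition is the identity of $C(H)$.
It follows that $C(H)$ is injective, and $H$ is zero-dimensional by Theorem \ref{main}.
Since separable spaces and supports of measures are ccc, Theorem \ref{local} is proved.

\begin{proof}[Proof of Corollary \ref{cor}]
The algebra $X$ can be identified with $C(Z)$ for a ccc Stonean space $Z$.

(a) The space $C(K)$ is injective, and there is a one-to-one operator $T:C(K)\to C(Z)$. The supports of the measures $T_z$ must then have dense union in $K$.
So $K$ is ccc by Lemma \ref{ccc}, and Theorem \ref{main} applies.

(b) If $Y$ is a closed complemented subalgebra then so is $Y+\er 1$. The latter algebra is of the form $C(K)$, and $K$ is zero-dimensional by (a).
Now $Y$ is either $C(K)$ or the ideal of functions vanishing at one point of $K$. In both cases its idempotents span a dense subspace.

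(c) Here $K$ is ccc and $C(K)$ embeds into $\ell_\infty$.
Every infinite-dimensional complemented subspace of $\ell_\infty$ is isomorphic to $\ell_\infty$ (Lindenstrauss \cite{Li67}).
So $C(K)$ is isomorphic to $\ell_\infty$ if and only if it is injective, and we apply Theorem \ref{char}.
\end{proof}

\section{Two examples}

Both examples use the following observation. Let $\Gamma$ be a discrete space and let $p$ be a free ultrafilter on $\en$.
The map $\gamma\mapsto\lim_{k\to p}(\gamma,k)$ extends to a continuous map $\beta\Gamma\to\beta(\Gamma\times\en)$, which is a right inverse of the extended projection.
So its image is a copy of $\beta\Gamma$ that contains no isolated point of $\beta(\Gamma\times\en)$, and there is a retraction onto this copy sending $(\gamma,k)$ to $\gamma$.

\begin{example}\label{sharp}
{\em For every $n\ge 1$ there is a separable compact space $K_n$ such that $C(K_n)$ is $n$-injective and $K_n^{[n-1]}\neq\emptyset$. If $n\ge 2$ then $K_n\notin\SSS_{n-1}$.}

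We construct $K_n$ together with a countable set $D_n$, a Gleason cover $q_n:\beta D_n\to K_n$ and an averaging family $(\mu_x)$ for $q_n$ such that
\begin{equation}\label{ind}
\|\mu_{q_n(d)}-\delta_d\|\le n-1\quad\mbox{for every } d\in D_n.
\end{equation}
By density, (\ref{ind}) gives $\|\mu_x\|\le n$ for all $x$, so $C(K_n)$ is $n$-injective. We start with $K_1=\beta\en$.

Given $K_n$, put $D_{n+1}=D_n\times\{0,1\}\times\en$ and $E=\beta D_{n+1}$. Let $r:E\to R$ be the retraction described above, where $R$ is identified with $\beta D_n\times\{0,1\}$.
Define $f:R\to K_n$ by $f(z,i)=q_n(z)$, and let $K_{n+1}=E\cup_f K_n$.
The natural map $q_{n+1}:E\to K_{n+1}$ is a Gleason cover whose set of multiple points is $K_n$. Hence $K_{n+1}^{[1]}=K_n$.

For $x\in K_n$ put $m_x=\mu_x\otimes\frac12(\delta_0+\delta_1)\in M(R)$. The measure
\[ \delta_e-\delta_{r(e)}+m_{f(r(e))}\]
depends continuously on $e\in E$, and it equals $m_{f(e)}$ for $e\in R$. So it depends only on $q_{n+1}(e)$, and it defines an averaging family for $q_{n+1}$.
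For $e=(d,i,k)\in D_{n+1}$ its distance from $\delta_e$ is
\[\|m_{q_n(d)}-\delta_{(d,i)}\|\le\|\mu_{q_n(d)}-\delta_d\|+\|\textstyle\frac12(\delta_0+\delta_1)-\delta_i\|\le n,\]
which is (\ref{ind}) for $n+1$.

Finally, suppose that $K_n\in\SSS_m$. Then there are closed sets $\emptyset=L_0\sub L_1\sub\dots\sub L_m=K_n$ such that each $L_i\sm L_{i-1}$ is homeomorphic to an open subset of a Stonean space.
By Lemma \ref{fspace}, $H^{[1]}\sub L_{i-1}$ for every closed ccc set $H\sub L_i$. All the sets $K_n^{[j]}$ are ccc, so $K_n^{[m]}=\emptyset$ and $m\ge n$.
\end{example}

\begin{example}\label{nonccc}
{\em There is $K\in\SSS_2$ such that $K^{[j]}=\beta\en\sm\en$ for every $j\ge 1$.}

Let $\Gamma$ be a discrete space of cardinality $\con$, let $E=\beta(\Gamma\times\en)$, and let $R\sub E$ be the copy of $\beta\Gamma$ described above.
Take a continuous map $f:R\to\beta\en$ whose range is $\beta\en\sm\en$, and put $K=E\cup_f\beta\en$.
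The natural map from the disjoint union of $E$ and $\beta\en$ onto $K$ is a Gleason cover. Its set of multiple points is $\beta\en\sm\en$, and this space has no non-empty extremally disconnected open subset.
\end{example}

The space of Example \ref{nonccc} is zero-dimensional, but it shows that the second part of Theorem \ref{main} fails without ccc.
Note also that $\beta[0,\infty)\sm[0,\infty)$ is a connected $F$-space, so the weaker assumption of Theorem \ref{local} does not make $K$ itself zero-dimensional.
We do not know whether $C(K)$ can be injective for a compact space $K$ that contains a non-degenerate continuum. By Theorem \ref{local}, all ccc subspaces of such a continuum would be zero-dimensional.

\end{document}
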